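\documentclass[11pt,twoside,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\allowdisplaybreaks

\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{\bf\Large John--Nirenberg Packings and Approximation Numbers\\
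of Commutators of Calder\'on--Zygmund Operators
\footnotetext{\hspace{-0.35cm} 2020 {\it Mathematics Subject Classification}.
Primary 42B20; Secondary 47B06, 47B47, 42B35, 46B70.
\endgraf {\it Key words and phrases.} John--Nirenberg space, Campanato space,
Calder\'on--Zygmund operator, commutator, singular value, $K$-functional.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1cm}

\begin{center}
\begin{minipage}{13cm}
{\small {\bf Abstract}\quad
Let $n\ge2$, $b\in\BMO(\rn)$, and $T$ be a non-degenerate
Calder\'on--Zygmund operator with a $1$-order standard kernel, such as a
Riesz transform. Let $J_N(b)$ be the supremum of all $\lambda$ such that $b$ has
mean oscillation at least $\lambda$ on $N$ disjoint cubes of arbitrary sizes.
We prove that the $N$th singular value of $[b,T]$ is comparable to $J_N(b)$,
with constants independent of both $N$ and $b$. The same is true of the
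approximation numbers on every ball Banach function space $X$ such that the maximal
operator is bounded on $X$ and on its associate space. This is a
higher-dimensional counterpart, up to constants, of the Adamyan--Arov--Krein formula.
It contains the criteria for boundedness, compactness, and membership in
Schatten classes, and it determines up to equivalence which sequences occur as
singular values. The main ingredient is that $J_N(b)$ is comparable to the
$K$-functional of the couple $(\BMO,\dot W^{1,n})$ at $N^{-1/n}$, which we prove together
with its version for Campanato spaces. It also follows that
Calder\'on--Zygmund operators of convolution type and the maximal operator
increase each $J_N$ by at most a fixed factor.}
\end{minipage}
\end{center}

\section{Introduction}

Below, a \emph{cube} is a closed cube of $\rn$ with edges parallel to the
axes, $\ell(Q)$ is the edge length of the cube $Q$, and a \emph{packing} is a
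finite family of pairwise disjoint cubes. For $s\in\zz_+:=\{0,1,\ldots\}$, we write
$\cp_s$ for the polynomials of degree at most $s$. If $f\in L^1_\loc(\rn)$, we put
$$f_Q:=\fint_Qf:=\frac1{|Q|}\int_Qf(x)\,dx\quad\text{and}\quad
\osc_s(f;Q):=\inf_{P\in\cp_s}\fint_Q|f-P|.$$
John and Nirenberg \cite{JN} measured oscillation in two ways: on one cube at a
time, which leads to $\BMO$, and over packings, which leads to $JN_r$. Both
constructions have versions of higher order; the second is due to Tao, Yang, and Yuan \cite{TYY}.

\begin{definition}\label{d-jn}
Let $s\in\zz_+$, $\alpha\in[0,\infty)$, and $r\in(1,\infty)$. The \emph{Campanato space}
$\cC_{\alpha,s}$ and the \emph{John--Nirenberg--Campanato space} $JN_{(r,1,s)_\alpha}$
consist of those $f\in L^1_\loc(\rn)$ for which, respectively,
$$\|f\|_{\cC_{\alpha,s}}:=\sup_Q|Q|^{-\alpha}\osc_s(f;Q)$$
and
$$\|f\|_{JN_{(r,1,s)_\alpha}}:=\sup_{\text{packings }\{Q_j\}}
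\bigg\{\sum_j|Q_j|\big[|Q_j|^{-\alpha}\osc_s(f;Q_j)\big]^r\bigg\}^{1/r}$$
are finite. In particular, $\BMO:=\cC_{0,0}$ and $JN_r:=JN_{(r,1,0)_0}$.
\end{definition}

Spaces defined by packings have been studied intensively in recent years.
Dafni et al.\ \cite{DHKY} proved that $JN_r\ne L^r$ and found a predual, Korte and
Takala \cite{KT} identified two vanishing subspaces with each other, and Dafni and Shaabani \cite{DS}
compared $JN_r$ with weak-type conditions on dyadic oscillations.

The relation of these spaces to the classical operators is delicate.
Jia et al.\ \cite{JTYYZ} pointed out this problem, and obtained a Calder\'on--Zygmund
theory by admitting only packings of congruent cubes. Dafni, Gibara, and
Takala \cite{DGT} have since shown that the Hardy--Littlewood maximal operator does
not preserve $JN_r$ of a cube. A congruent packing, however, sees only one scale.
In this article the sizes of the cubes are left free, and their number is prescribed instead.

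\begin{definition}\label{d-num}
Let $s\in\zz_+$, $\alpha\in[0,\infty)$, and $N\in\nn$. The $N$th
\emph{John--Nirenberg number} of $f\in L^1_\loc(\rn)$ is
$$J_N^{\alpha,s}(f):=\sup_{\text{packings }\{Q_1,\ldots,Q_N\}}\
\min_{1\le j\le N}|Q_j|^{-\alpha}\osc_s(f;Q_j).$$
\end{definition}

\begin{remark}\label{r-num}
\begin{itemize}
\item[(i)] These numbers do not increase with $N$, and the first one is
$\|f\|_{\cC_{\alpha,s}}$. Requiring only disjoint interiors gives the same numbers, since the cubes can be shrunk slightly.
\item[(ii)] Ordering the cubes of a packing by their oscillations gives
$$\sup_NN^{1/r}J_N^{\alpha,s}(f)\le\|f\|_{JN_{(r,1,s)_{\alpha+1/r}}}
\le\bigg\{\sum_N\big[J_N^{\alpha,s}(f)\big]^r\bigg\}^{1/r}.$$
The left-hand side is the weak version of the John--Nirenberg--Campanato norm.
\item[(iii)] Bourgain, Brezis, and Mironescu \cite{BBM} also limit the number of cubes, but their cubes are congruent.
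\end{itemize}
\end{remark}

We show that the numbers $J_N:=J_N^{0,0}$ are spectral data of Calder\'on--Zygmund
theory. For a bounded operator $A$ on a Banach space $X$, the \emph{approximation numbers} are
$$a_N(A;X):=\inf\big\{\|A-F\|_{X\to X}:\ \rank F<N\big\},\quad N\in\nn.$$
On a Hilbert space they are the singular values. Let $[b,T]f:=bTf-T(bf)$.
When $n=1$ and $T$ is the Hilbert transform, $[b,T]$ splits into two Hankel operators.
By the theorem of Adamyan, Arov, and Krein \cite{AAK}, the $N$th singular value of a Hankel operator
is the distance from its symbol to the meromorphic symbols with fewer than $N$ poles; see also \cite{Pe}.

For $n\ge2$, Coifman, Rochberg, and Weiss \cite{CRW} characterized the boundedness of $[b,T]$,
and Uchiyama \cite{U} its compactness. Janson and Wolff \cite{JW} proved that membership
in the Schatten class $S^r$ is a Besov condition when $r>n$, and forces $b$ to be constant when $r\le n$.
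Rochberg and Semmes \cite{RS} treated the Schatten--Lorentz classes by comparing singular values
with dyadic oscillations in an averaged sense. The class $S^{n,\infty}$ corresponds to
$\dot W^{1,n}$; see \cite{CST,LMSZ,Fr}, and \cite{FSZ} for the asymptotics within this class.
Extensions to weighted $L^2$ spaces and to metric spaces are in \cite{GLW,H24}, and
boundedness and compactness on ball Banach function spaces are in \cite{TYYZ}.
As far as we know, no two-sided estimate valid for each singular value and each symbol
has been obtained when $n\ge2$.

Our main result, Theorem \ref{t-main} below, provides such an estimate.
Let $n\ge2$, let $T$ be non-degenerate with a $1$-order standard kernel, and let
the maximal operator be bounded on the ball Banach function space $X$ and on $X'$.
Then, uniformly in $b\in\BMO$ and $N\in\nn$,
\begin{align}\label{e-main}
a_N([b,T];X)\sim J_N(b)
&\sim\inf_{\#Z<N}\|b\|_{\BMO(\rn\setminus Z)}\\
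&\sim\inf_h\big\{\|b-h\|_{\BMO}+N^{-1/n}\|\nabla h\|_{L^n}\big\}.\nonumber
\end{align}
Here $\|b\|_{\BMO(\rn\setminus Z)}$ is computed over the cubes which miss the finite set $Z$.
Thus the poles in the Adamyan--Arov--Krein formula are replaced by punctures.
The result is new already for a Riesz transform on $L^2(\rn)$. It implies that the
singular values are, term by term, quasiconformally invariant up to constants
(Corollary \ref{c-cons}). It also shows that a non-increasing positive sequence $\{\sigma_N\}$ is equivalent to
the singular values of some commutator exactly when $N^{1/n}\sigma_N$ is almost increasing (Corollary \ref{c-inv}).

The difficulty is that averaged estimates control a single singular value only if the
sequence is known not to drop abruptly. We prove that this regularity is automatic. It comes from the last
equivalence in \eqref{e-main}, which is a formula for a $K$-functional and which we establish
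for Campanato spaces as well (Theorem \ref{t-K}). The cubes of large oscillation are first pierced by $O(N)$ points.
The complement of these points consists of long empty annuli and of a remainder whose quasihyperbolic
volume is $O(N)$. The variation of the function along the annuli is removed at a cost in $\BMO$ which does not depend on $N$,
and what is left has $n$-energy $O(N)$. The same formula shows that convolution Calder\'on--Zygmund operators and the
maximal operator are bounded with respect to each John--Nirenberg number (Theorem \ref{t-stab}).
By Remark \ref{r-num}(ii), these results concern the part $\alpha\ge1/r$ of the scale
$JN_{(r,1,s)_\alpha}$; we make no claim about $JN_r$ itself.

Several ideas in the proofs have earlier sources. Counting eigenvalues by disjoint cubes goes back to
Fefferman and Phong \cite{Fe}. Long rings are singled out in the approximation
theorems of Cohen et al.\ \cite{CDPX} and Brudnyi \cite{Br}. Near-minimizers for other couples are built from
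Whitney-type coverings by Kislyakov and Kruglyak \cite{KK}. Further borrowings are indicated where they occur.

The rest of the article consists of two sections.

Section \ref{s2} is about John--Nirenberg numbers. Subsection \ref{s21} collects the geometry of finite sets,
Subsection \ref{s22} proves the formula for the $K$-functional, and Subsection \ref{s23} applies it to
Calder\'on--Zygmund and maximal operators.

Section \ref{s3} is about commutators. After the preliminaries of Subsection \ref{s31},
we construct approximations of finite rank in Subsection \ref{s32}. In Subsection \ref{s33} we prove the lower
estimate, the main theorem, and its consequences.

We close the introduction by fixing notation. We write $A\ls B$ if $A\le CB$, where $C$ does not depend
on the functions, cubes, finite sets, and indices $N$, $M$ involved, and $A\sim B$ if $A\ls B\ls A$.
The cube $\lambda Q$ is concentric with $Q$ and has edge length $\lambda\ell(Q)$.
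Distances are Euclidean, $\mathbf 1_E$ is the indicator of $E$, and $t'$ is the exponent conjugate to $t$.
The maximal operator is $\cm f(x):=\sup_{Q\ni x}\fint_Q|f|$, and $\cm_tf:=[\cm(|f|^t)]^{1/t}$.
Functions may be complex-valued.

\section{John--Nirenberg Numbers and $K$-Functionals}\label{s2}

In this section we compute the $K$-functional between a Campanato space and the Sobolev
space with the same scaling. The standing assumptions are
\begin{equation}\label{e-par}
n\ge2,\quad s\in\zz_+,\quad k:=s+1,\quad p\in(1,\infty),\quad
\gamma:=n\alpha:=k-\frac np\ge0.
\end{equation}
The case needed for commutators is $s=0$ and $p=n$, so that $\alpha=0$.
We abbreviate $\cC:=\cC_{\alpha,s}$, $J_N:=J_N^{\alpha,s}$, and
$$\omega(f;Q):=\ell(Q)^{-\gamma}\osc_s(f;Q).$$
Let $\dot W^{k,p}$ be the space of all $h\in W^{k,1}_\loc(\rn)$ with $\nabla^kh\in L^p$, and let
$$\ck(t,f):=\inf_{h\in\dot W^{k,p}}\big\{\|f-h\|_\cC+t\|\nabla^kh\|_{L^p}\big\},\quad t>0.$$
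The Poincar\'e and H\"older inequalities give, for $h\in W^{k,1}_\loc(\rn)$,
\begin{equation}\label{e-poin}
\omega(h;Q)\ls\ell(Q)^{n/p}\fint_Q|\nabla^kh|\le\|\nabla^kh\|_{L^p(Q)}.
\end{equation}

\subsection{Finite Sets and Their Necks}\label{s21}

This subsection is purely geometric. Its first lemma is folklore.

\begin{lemma}\label{l-pierce}
If a family of cubes does not contain $N$ pairwise disjoint members, then some set of at most
$2^n(N-1)$ points meets every member.
\end{lemma}

\begin{proof}
We may assume that $N\ge2$. Suppose first that the family is finite. Select a smallest cube, keep its $2^n$ vertices,
and discard all the cubes which meet it. Each discarded cube contains one of these vertices. Repeat this with the remaining cubes.
The selected cubes are disjoint, so there are at most $N-1$ steps.

In general, let $m:=2^n(N-1)$. For a member $Q$, the $m$-tuples having an entry in $Q$
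form a closed subset of the compact space $(\rn\cup\{\infty\})^m$. By the finite case, these closed sets have the finite intersection
property. The finite entries of a tuple in their intersection form the required set.
\end{proof}

Let $Z\subset\rn$ be finite and non-empty, and put $d(x):=\dist(x,Z)$. For non-empty $S\subset Z$, let
$r_S:=\diam S$ and $R_S:=\dist(S,Z\setminus S)$, where $R_Z:=\infty$. We call $S$ a \emph{cluster} if $R_S>2^{10}r_S$.
Every singleton is a cluster, and so is $Z$. For each cluster we fix a point $z_S\in S$ and set
\begin{align*}
A_S&:=\{x\in\rn:\ 4r_S<|x-z_S|<R_S/4\},\\
A_S'&:=\{x\in\rn:\ 8r_S\le|x-z_S|\le R_S/8\},\\
A_S''&:=\{x\in\rn:\ 16r_S<|x-z_S|<R_S/16\}.
\end{align*}
The sets $A_S$ are the \emph{necks} of $Z$, and $\Theta:=\rn\setminus(Z\cup\bigcup_SA_S'')$ is the \emph{thick part}.
Part (iii) of the next lemma is a form of the linear bound for well-separated pairs \cite{CK};
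our proof uses the farthest point ordering of \cite{Go}.

\begin{lemma}\label{l-neck}
The following statements hold, with constants depending only on $n$.
\begin{itemize}
\item[\rm(i)] The necks are pairwise disjoint, and $\frac34|x-z_S|\le d(x)\le|x-z_S|$ for $x\in A_S$.
\item[\rm(ii)] For every cube $Q$,
$\displaystyle\sum_{\{S:\ A_S'\cap Q\ne\emptyset\}}\min\{1,R_S/\ell(Q)\}^n\ls1$.
\item[\rm(iii)] $\int_\Theta d(x)^{-n}\,dx\ls\#Z$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x\in A_S$ and $t:=|x-z_S|$. Then $\frac34t\le|x-z|\le\frac54t$ for $z\in S$, while $|x-z|>3t$
for $z\in Z\setminus S$. This gives the bounds on $d(x)$. It also shows that $S=Z\cap B(x,2d(x))$.
Thus $x$ determines $S$, and (i) follows.

For (ii), let $x\in A_S'\cap Q$ and $\eta:=\min\{\ell(Q),R_S\}/64$. Move $x$ radially away from $z_S$ by the
distance $2\eta$, in any direction if $x=z_S$. The ball of radius $\eta$ about the new point lies in $A_S\cap3Q$.
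By (i) these balls are disjoint, and comparing volumes gives (ii).

We turn to (iii). Let $x\in\Theta$, $d:=d(x)$, and let $z\in Z$ be a nearest point to $x$. We claim that some $z'\in Z$ satisfies
\begin{equation}\label{e-pair}
d/100\le|z'-z|\le100d.
\end{equation}
Otherwise $S:=Z\cap B(z,d/100)$ has $r_S<d/50$ and $R_S>99d$, so it is a cluster. Since $d\le|x-z_S|\le1.01d$,
we would have $x\in A_S''$, a contradiction.

Enumerate $Z=\{z_1,\ldots,z_m\}$ so that, for $i\ge2$, the point $z_i$ is as far as possible from
$\{z_1,\ldots,z_{i-1}\}$. Call this distance $\rho_i$, and put $\rho_1:=\infty$. The numbers $\rho_i$ do not increase.
Hence, for any $t>0$, each point of $Z$ is at distance less than $t$ from some $z_i$ with $\rho_i\ge t$.
Apply this to $z$ and $z'$ with $t:=d/200$. By \eqref{e-pair}, we get two different points, which we label
$z_j$ and $z_i$ with $j<i$. They satisfy
$$d/200\le\rho_i\le|z_i-z_j|\le101d\quad\text{and}\quad|x-z_i|\le102d.$$
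Therefore $\Theta$ is covered by the sets $\{x:\ |x-z_i|\le20400\rho_i,\ d(x)\ge\rho_i/101\}$ with $2\le i\le m$.
The integral of $d^{-n}$ over each of them is bounded by a dimensional constant.
\end{proof}

\subsection{A Formula for the $K$-Functional}\label{s22}

We now decompose a function whose oscillation is small on all the cubes which miss $Z$.
The first step is the usual Whitney smoothing.

\begin{lemma}\label{l-whit}
Let $f\in L^1_\loc(\rn)$ satisfy $\omega(f;Q)\le1$ whenever $Q\cap Z=\emptyset$. Then there is
$g\in C^\infty(\rn\setminus Z)\cap L^1_\loc(\rn)$ such that $\|f-g\|_\cC\ls1$ and $|\nabla^kg|\ls d^{-n/p}$ on $\rn\setminus Z$.
\end{lemma}

\begin{proof}
Consider the maximal dyadic cubes $W$ with $\dist(W,Z)\ge20\sqrt n\,\ell(W)$. They tile $\rn\setminus Z$, and
$d\sim\ell(W)$ on $9W$. If $V$ and $W$ are two of them and $2V$ meets $W$, then
$\ell(W)/2\le\ell(V)\le2\ell(W)$ and $2V\subset9W$. Take a smooth partition of unity $\{\varphi_V\}$ on $\rn\setminus Z$,
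with $\varphi_V$ supported in $2V$ and $|\nabla^j\varphi_V|\ls\ell(V)^{-j}$ for $j\le k$.
Let $P_V\in\cp_s$ be a best approximation of $f$ in $L^1(2V)$, and put $g:=\sum_V\varphi_VP_V$.

Fix $W$, and let $P\in\cp_s$ be a best approximation of $f$ in $L^1(9W)$. If $2V$ meets $W$, then
$\fint_{2V}|P_V-P|\ls\ell(W)^\gamma$. All norms on $\cp_s$ are equivalent, so
$|\nabla^j(P_V-P)|\ls\ell(W)^{\gamma-j}$ on $W$. Since $g-P=\sum_V\varphi_V(P_V-P)$, we obtain
\begin{equation}\label{e-whit}
\sup_W|\nabla^kg|\ls\ell(W)^{\gamma-k}=\ell(W)^{-n/p}\quad\text{and}\quad
\int_W|f-g|\ls\ell(W)^\gamma|W|.
\end{equation}

Let $Q$ be a cube. If $\dist(Q,Z)\ge\ell(Q)$, then $\omega(f;Q)\le1$, and $\omega(g;Q)\ls1$ by \eqref{e-poin} and \eqref{e-whit}.
Otherwise every $W$ which meets $Q$ lies in a fixed dilate of $Q$. As $\gamma\ge0$, summing \eqref{e-whit} gives
$\int_Q|f-g|\ls\ell(Q)^\gamma|Q|$. In both cases $\omega(f-g;Q)\ls1$, and the second case also shows that $g\in L^1_\loc(\rn)$.
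\end{proof}

The function $d^{-n/p}$ does not belong to $L^p$, because a long neck has large quasihyperbolic volume.
The next lemma removes $\nabla^kg$ from all the necks at once.

\begin{lemma}\label{l-surg}
Let $g\in C^\infty(\rn\setminus Z)$ satisfy $|\nabla^kg|\le d^{-n/p}$. Then there is $u\in\cC\cap C^\infty(\rn\setminus Z)$ such that
$\|u\|_\cC\ls1$, $|\nabla^ku|\ls d^{-n/p}$ on $\rn\setminus Z$, and $\nabla^ku=\nabla^kg$ on $A_S''$ for every cluster $S$.
\end{lemma}

\begin{proof}
Fix a cluster $S$. For $\rho\in[8r_S,R_S/16]\cap(0,\infty)$, the annulus
$\Gamma_\rho:=\{x:\ \rho\le|x-z_S|\le2\rho\}$ lies in $A_S$. Let $P_\rho$ be the Taylor polynomial of degree $s$ of $g$ at some point of
$\Gamma_\rho$. Because $n\ge2$, any two points of $\Gamma_\rho$ are joined in $\Gamma_\rho$ by a path of length $O(\rho)$.
Integrating along such paths and using Lemma \ref{l-neck}(i), we get
\begin{equation}\label{e-ann}
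|\nabla^j(g-P_\rho)|\ls\rho^{\gamma-j}\quad\text{on }\Gamma_\rho,\quad0\le j\le k.
\end{equation}

Choose $\chi\in C_c^\infty(B(0,2))$ equal to $1$ on $B(0,1)$, and set
$$\chi^-(x):=\chi\Big(\frac{x-z_S}{8r_S}\Big),\quad P^-:=P_{8r_S},\quad
\chi^+(x):=\chi\Big(\frac{x-z_S}{R_S/16}\Big),\quad P^+:=P_{R_S/16}.$$
If $r_S=0$, take instead $\chi^-:=0$ and $P^-:=0$. If $R_S=\infty$, take instead $\chi^+:=1$ and $P^+:=0$. Define
$$u_S:=\chi^+\big[(1-\chi^-)g+\chi^-P^--P^+\big].$$
Only the values of $g$ on $A_S'$ enter this formula. Thus $u_S$ is smooth on $\rn$, except at $z_S$ when $r_S=0$.
With $t:=|x-z_S|$, we have
$$u_S=\begin{cases}
P^--P^+,&t<8r_S,\\
(1-\chi^-)(g-P^-)+P^--P^+,&8r_S\le t\le16r_S,\\
g-P^+,&16r_S<t<R_S/16,\\
\chi^+(g-P^+),&R_S/16\le t\le R_S/8,\\
0,&t>R_S/8.
\end{cases}$$
Hence $\nabla^ku_S=\nabla^kg$ on $A_S''$ and, by \eqref{e-ann},
\begin{equation}\label{e-uS}
|\nabla^ku_S(x)|\ls|x-z_S|^{-n/p}\mathbf 1_{A_S'}(x),\quad x\ne z_S.
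\end{equation}

We check that $u_S\in W^{k,1}_\loc(\rn)$, which needs proof only when $r_S=0$. Integrating \eqref{e-uS} along rays shows
that all the derivatives of order at most $k$ are $O(|x-z_S|^{-n/p})$ near $z_S$. They are locally integrable because $p>1$.
Almost every line parallel to an axis misses $z_S$, so they are also the distributional derivatives.

Let $Q$ be a cube. From \eqref{e-poin} and \eqref{e-uS}, we have $\omega(u_S;Q)\ls1$, and $\omega(u_S;Q)=0$ if $Q$ misses $A_S'$.
If $R_S<\infty$, then $u_S$ is supported in a ball of radius $R_S/8$, whence
$$\|u_S\|_{L^1}\ls R_S^k\|\nabla^ku_S\|_{L^1}\ls R_S^{n+\gamma}
\quad\text{and}\quad\omega(u_S;Q)\ls[R_S/\ell(Q)]^{n+\gamma}.$$
In all cases $\omega(u_S;Q)\ls\min\{1,R_S/\ell(Q)\}^n$.

Now let $u:=\sum_Su_S$. Lemma \ref{l-neck}(ii) gives $\omega(u;Q)\ls1$ for every cube $Q$.
The other two assertions follow from \eqref{e-uS} and Lemma \ref{l-neck}(i), since $A_S'\setminus Z\subset A_S$.
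\end{proof}

\begin{proposition}\label{p-dec}
Let $f\in L^1_\loc(\rn)$ and $\lambda>0$. If $\omega(f;Q)\le\lambda$ whenever $Q\cap Z=\emptyset$, then there is
$\phi\in C_c^\infty(\rn)$ such that
$$\|f-\phi\|_\cC\ls\lambda\quad\text{and}\quad\|\nabla^k\phi\|_{L^p}\ls(\#Z)^{1/p}\lambda.$$
\end{proposition}

\begin{proof}
We may take $\lambda=1$. Let $g$ be given by Lemma \ref{l-whit}, and let $u$ be given by Lemma \ref{l-surg} for this $g$,
after adjusting a constant. The function $h:=g-u$ is smooth on $\rn\setminus Z$, and
$|\nabla^kh|\ls d^{-n/p}\mathbf 1_\Theta$ there.

For a singleton $S$, the set $A_S''$ is a punctured neighborhood of $z_S$, and $A_Z''$ is a neighborhood of infinity. These sets
are connected because $n\ge2$, so on each of them $h$ agrees with an element of $\cp_s$. Therefore $h=P+\phi$ on $\rn\setminus Z$,
with $P\in\cp_s$ and $\phi\in C_c^\infty(\rn)$. Lemma \ref{l-neck}(iii) gives
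$\|\nabla^k\phi\|_{L^p}^p\ls\#Z$. Finally, $f-\phi=(f-g)+u+P$ has bounded norm in $\cC$.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{t-K}
Assume \eqref{e-par}. For any $f\in L^1_\loc(\rn)$ and $N\in\nn$,
\begin{align*}
J_N(f)&\sim\sup_{\text{\rm packings }\{Q_1,\ldots,Q_N\}}\bigg[\frac1N\sum_{j=1}^N\omega(f;Q_j)^p\bigg]^{1/p}\\
&\sim\inf_{\#Z<N}\ \sup_{Q\cap Z=\emptyset}\omega(f;Q)\sim\ck(N^{-1/p},f),
\end{align*}
with constants depending only on $n$, $s$, and $p$. Moreover, for any $\lambda>J_N(f)$, there is $\phi\in C_c^\infty(\rn)$ such that
\begin{equation}\label{e-near}
\|f-\phi\|_\cC+N^{-1/p}\|\nabla^k\phi\|_{L^p}\ls\lambda.
\end{equation}
\end{theorem}

\begin{proof}
Denote the second and the third quantities by $J_N^*(f)$ and $D_N(f)$. For any $h\in\dot W^{k,p}$ and any packing of $N$ cubes,
\eqref{e-poin} gives
$$\bigg[\frac1N\sum_{j=1}^N\omega(f;Q_j)^p\bigg]^{1/p}\ls\|f-h\|_\cC+N^{-1/p}\|\nabla^kh\|_{L^p}.$$
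Thus $J_N(f)\le J_N^*(f)\ls\ck(N^{-1/p},f)$.

Let $\lambda>J_N(f)$. No $N$ of the cubes with $\omega(f;Q)>\lambda$ are pairwise disjoint. By Lemma \ref{l-pierce},
all of them meet a set $Z$ with $\#Z\le2^n(N-1)$. Adding a point if $Z$ is empty and applying
Proposition \ref{p-dec}, we obtain \eqref{e-near}. Hence $\ck(N^{-1/p},f)\ls J_N(f)$.

It remains to treat $D_N(f)$. A set of fewer than $N$ points misses one of any $N$ disjoint cubes, so $J_N(f)\le D_N(f)$.
Conversely, let $M:=\lceil2^{-n}N\rceil$. Then $2^n(M-1)<N$, and Lemma \ref{l-pierce} yields
$$D_N(f)\le J_M(f)\ls\ck(M^{-1/p},f)\le2^{n/p}\ck(N^{-1/p},f).$$
All four quantities are therefore equivalent.
\end{proof}

Since $\ck(t,f)/t$ does not increase with $t$, we get the following regularity property.

\begin{corollary}\label{c-reg}
Assume \eqref{e-par}. For any $f\in L^1_\loc(\rn)$ and any positive integers $N\le M$,
$$J_M(f)\le J_N(f)\ls(M/N)^{1/p}J_M(f).$$
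\end{corollary}

\subsection{Calder\'on--Zygmund and Maximal Operators}\label{s23}

In this subsection we show that the classical operators respect each John--Nirenberg number.
The terminology for kernels is that of \cite{JTYYZ}, and the non-degeneracy condition is that of \cite{H21}.

\begin{definition}\label{d-cz}
Let $m\in\zz_+$ and $\delta\in(0,1]$. A function $K$, defined off the diagonal of $\rn\times\rn$, is an
\emph{$m$-order standard kernel} with exponent $\delta$ if, for all multi-indices $\nu$ with $|\nu|\le m$,
$$|\partial_y^\nu K(x,y)|\le\frac C{|x-y|^{n+|\nu|}},\qquad
|\partial_y^\nu K(x,y)-\partial_y^\nu K(x,z)|\le\frac{C|y-z|^\delta}{|x-y|^{n+|\nu|+\delta}}$$
whenever $|x-y|\ge2|y-z|$ and $x\ne y$, and if the same holds for the kernel $K(y,x)$.

A \emph{Calder\'on--Zygmund operator} with kernel $K$ is a bounded operator $T$ on $L^2(\rn)$ such that
$Tf(x)=\int K(x,y)f(y)\,dy$ for compactly supported $f\in L^2(\rn)$ and almost every $x$ outside the support of $f$.
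It is \emph{non-degenerate} if there is $c_0>0$ such that, for all $y\in\rn$ and $\rho>0$, some $x$ with $|x-y|\ge\rho$ satisfies
$|K(x,y)|\ge c_0\rho^{-n}$.
\end{definition}

Suppose that $T$ is a principal value convolution operator of this kind, with an $s$-order standard kernel, and that $\gamma<s+\delta$.
Then $T$ has a modification $\widetilde T$ which is linear modulo $\cp_s$, is bounded on $\cC$, and satisfies
$\widetilde T\phi-T\phi\in\cp_s$ for $\phi\in L^2(\rn)$. This follows from
\cite[Remark 2.10, Proposition 2.12, and Theorem 2.25]{JTYYZ}, applied to the transposed kernel, because Campanato
spaces with $\alpha\ge0$ do not depend on the inner exponent.

We also need the Sobolev--Poincar\'e inequality: for each $\sigma\in[1,\infty)$, there is $\tau\in(1,n)$ such that
\begin{equation}\label{e-sp}
\bigg(\fint_Q|\phi-\phi_Q|^\sigma\bigg)^{1/\sigma}\ls\ell(Q)\bigg(\fint_Q|\nabla\phi|^\tau\bigg)^{1/\tau}.
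\end{equation}

\begin{theorem}\label{t-stab}
Assume \eqref{e-par}. The following estimates hold uniformly in $N\in\nn$.
\begin{itemize}
\item[\rm(i)] If $\widetilde T$ is as above and $f\in\cC$, then $J_N(\widetilde Tf)\ls J_N(f)$.
\item[\rm(ii)] If $s=0$, $p=n$, $f\in\BMO$, and $\cm f\not\equiv\infty$, then $J_N(\cm f)\ls J_N(f)$.
\end{itemize}
In particular, these operators are bounded in the weak John--Nirenberg--Campanato norms
of Remark {\rm\ref{r-num}(ii)}, in which all packings are admitted.
\end{theorem}

\begin{proof}
Let $\lambda>J_N(f)$, and let $\phi$ satisfy \eqref{e-near}. The operator $T$ commutes with derivatives and is bounded on $L^p$. Hence
$$\ck(N^{-1/p},\widetilde Tf)\le\|\widetilde T(f-\phi)\|_\cC+N^{-1/p}\|T\nabla^k\phi\|_{L^p}\ls\lambda,$$
and Theorem \ref{t-K} gives (i).

In (ii) we may assume that $f\ge0$, because $J_N(|f|)\le J_N(f)$. Take $\tau$ from \eqref{e-sp} with $\sigma=2$, and let
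$H:=\cm_\tau(|\nabla\phi|)$. Then $\|H\|_{L^n}\ls N^{1/n}\lambda$. For a cube $Q$, put $\lambda_Q:=\lambda+\ell(Q)\inf_QH$.
As in \cite{BDS}, write $\cm f=\max\{m_1,m_2\}$ on $Q$, where $m_1$ is the supremum over the cubes smaller than $Q$ and
$m_2$ is the supremum over the others.

On $Q$ we have $|m_1-f_{3Q}|\le\cm((f-f_{3Q})\mathbf 1_{3Q})$. The $L^2$ boundedness of $\cm$, the
John--Nirenberg inequality for $f-\phi$, and \eqref{e-sp} give $\osc_0(m_1;Q)\ls\lambda_Q$.

The function $m_2$ is finite because $\cm f\not\equiv\infty$. Let $x,y\in Q$, and let $R\ni x$ be a cube with $\ell(R)\ge\ell(Q)$.
The cube $Q$ and all the cubes $R+t(y-x)$, $0\le t\le1$, lie in $3R$. Thus
$$|f_R-f_{R+y-x}|\ls\|f-\phi\|_\BMO+\ell(Q)\fint_{3R}|\nabla\phi|\ls\lambda_Q.$$
It follows that $|m_2(x)-m_2(y)|\ls\lambda_Q$, and so $\osc_0(\cm f;Q)\ls\lambda_Q$.

For a packing of $N$ cubes, $\sum_j[\ell(Q_j)\inf_{Q_j}H]^n\le\|H\|_{L^n}^n\ls N\lambda^n$.
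Hence $\min_j\lambda_{Q_j}\ls\lambda$, which proves (ii).
\end{proof}

\section{Approximation Numbers of Commutators on Ball Banach Function Spaces}\label{s3}

In this section we prove \eqref{e-main}. From now on $n\ge2$, $s=0$, and $p=n$. Thus $\cC=\BMO$,
$J_N=J_N^{0,0}$, and $\ck$ is the $K$-functional of $(\BMO,\dot W^{1,n})$.
We fix a Calder\'on--Zygmund operator $T$, not necessarily of convolution type,
whose kernel $K$ is a $1$-order standard kernel with exponent $\delta$.

\subsection{Ball Banach Function Spaces}\label{s31}

We use the class of spaces introduced in \cite{SHYY}.

\begin{definition}\label{d-X}
A \emph{ball Banach function space} is a Banach space $X$ of measurable functions on $\rn$ with the following properties:
\begin{itemize}
\item[(i)] $|g|\le|f|$ implies $\|g\|_X\le\|f\|_X$;
\item[(ii)] $0\le f_j\uparrow f$ implies $\|f_j\|_X\uparrow\|f\|_X$;
\item[(iii)] for every ball $B$, $\mathbf 1_B\in X$ and $\int_B|f|\le C_B\|f\|_X$.
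\end{itemize}
Its \emph{associate space} $X'$ has the norm $\|g\|_{X'}:=\sup_{\|f\|_X\le1}\int|fg|$.
We call $X$ \emph{admissible} if $\cm$ is bounded on both $X$ and $X'$.
\end{definition}

By the Lorentz--Luxemburg theorem (see \cite{LN}), $\|f\|_X=\sup_{\|g\|_{X'}\le1}\int|fg|$.
Admissible spaces include $L^r(w)$ with $r\in(1,\infty)$ and $w\in A_r$, as well as the variable Lebesgue spaces whose exponents
are globally log-H\"older continuous and bounded away from $1$ and $\infty$.

For $b\in\BMO$ and $w\in A_2$, the commutator $[b,T]$ extends from the bounded functions with compact support to $L^2(w)$, with
\begin{equation}\label{e-A2}
\|[b,T]\|_{L^2(w)\to L^2(w)}\ls[w]_{A_2}^2\|b\|_\BMO;
\end{equation}
see \cite{CPP,H12}. These extensions are consistent: $[b,T]f$ is the limit, locally in measure, of $[b,T]f_j$, where
$f_j:=f\mathbf 1_{\{x:\,|x|\le j,\,|f(x)|\le j\}}$.
The next lemma is a known consequence of the Rubio de Francia iteration (compare \cite{LO,TYYZ}), and we include the short proof.

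\begin{lemma}\label{l-rdf}
Let $X$ be admissible. Then $\cm_t$ is bounded on $X$ and on $X'$ for some $t>1$.
Moreover, $X\subset\bigcup_{w\in A_2}L^2(w)$ and $\|[b,T]\|_{X\to X}\ls\|b\|_\BMO$.
\end{lemma}

\begin{proof}
Let $L$ bound the norms of $\cm$ on $X$ and $X'$, and let $\|f\|_X=\|g\|_{X'}=1$. Put
$$u:=\sum_{j\ge0}(2L)^{-j}\cm^j|f|\quad\text{and}\quad v:=\sum_{j\ge0}(2L)^{-j}\cm^j|g|.$$
Then $|f|\le u$, $|g|\le v$, $\|u\|_X\le2$, $\|v\|_{X'}\le2$, and the $A_1$ constants of $u$ and $v$ are at most $2L$.
The reverse H\"older inequality gives $t>1$, depending only on $n$ and $L$, such that $\cm_tf\le\cm_tu\ls u$ and $\cm_tg\ls v$.

The weight $w:=v/u$ satisfies $[w]_{A_2}\le4L^2$. Both $\int|f|^2w$ and $\int|g|^2w^{-1}$ are at most $\int uv\le4$.
Hence \eqref{e-A2} gives $\int|g\,[b,T]f|\ls\|b\|_\BMO$, and we take the supremum over $g$.
\end{proof}

\subsection{Approximation by Operators of Finite Rank}\label{s32}

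By \eqref{e-near}, it is enough to approximate commutators with smooth symbols. For $X=L^2(\rn)$, the next estimate
is known \cite{RS,CST,LMSZ,H24}. We prove it on admissible spaces by following the scheme of Rochberg and Semmes \cite{RS},
in which the kernel is cut into Whitney pieces and all but finitely many of them are summed by a Carleson condition.

\begin{proposition}\label{p-up}
Let $X$ be admissible. For any $\phi\in C_c^\infty(\rn)$ and $N\in\nn$,
$$a_N([\phi,T];X)\ls N^{-1/n}\|\nabla\phi\|_{L^n}.$$
\end{proposition}

\begin{proof}
Normalize $\|\nabla\phi\|_{L^n}=1$. Take $t$ from Lemma \ref{l-rdf}, and then $\tau$ from \eqref{e-sp} with $\sigma=t'$.
Let $H:=\cm_\tau(|\nabla\phi|)$, so that $\|H\|_{L^n}\ls1$. In this proof, $Q$ and $R$ denote half-open dyadic cubes. Set
$$c_Q:=\ell(Q)\inf_QH\quad\text{and}\quad w_Q:=\ell(Q)\fint_QH\le\|H\|_{L^n}.$$

\emph{Step 1: two dyadic estimates.} Let $\mu>0$. If $w_Q>\mu$ and $x\in Q$, then $\ell(Q)>\mu/\cm H(x)$.
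Summing a geometric series, we find that
\begin{equation}\label{e-count}
\#\{Q:\ w_Q>\mu\}=\int_{\rn}\sum_{\{Q\ni x:\ w_Q>\mu\}}\frac{dx}{|Q|}
\le2\mu^{-n}\int_{\rn}(\cm H)^n\ls\mu^{-n}.
\end{equation}
Next, for every $R$,
$$\sum_{Q\subset R}c_Q|Q|\le\sum_{j\ge0}2^{-j}\ell(R)\int_RH=2w_R|R|.$$
Let $0\le G\in L^1(\rn)$ and $\lambda>0$. Apply the last inequality to the maximal cubes $R$ among those with $w_R\le\mu$ and $\inf_RG>\lambda$.
These are disjoint subsets of $\{G>\lambda\}$. Integrating in $\lambda$, we obtain
\begin{equation}\label{e-carl}
\sum_{\{Q:\ w_Q\le\mu\}}c_Q|Q|\inf_QG\le2\mu\int_{\rn}G.
\end{equation}

\emph{Step 2: decomposition of the kernel.} Let $\widehat Q$ be the parent of $Q$, and let $E_Q:=3\widehat Q\setminus3Q\subset7Q$.
The sets $Q\times E_Q$ partition $\{(x,y):\ x\ne y\}$, and $|x-y|\sim\ell(Q)$ on $Q\times E_Q$.
Let $\|f\|_X=\|g\|_{X'}=1$ and $G:=\cm_tf\cdot\cm_tg$. Then $\int G\ls1$ by Lemma \ref{l-rdf}.
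Adding and subtracting $\phi_{7Q}$, and using the H\"older inequality and \eqref{e-sp}, we get
\begin{equation}\label{e-piece}
\frac1{|Q|}\int_Q\int_{E_Q}|\phi(x)-\phi(y)|\,|f(y)|\,|g(x)|\,dy\,dx\ls c_Q|Q|\inf_QG.
\end{equation}
Since $\sup_Qw_Q<\infty$, \eqref{e-carl} and \eqref{e-piece} show that the integral in
\begin{equation}\label{e-ker}
[\phi,T]f(x)=\int_{\rn}[\phi(x)-\phi(y)]K(x,y)f(y)\,dy
\end{equation}
converges absolutely for almost every $x$.

To verify \eqref{e-ker}, first let $f$ and $g$ be bounded with compact support. In $\int g\,[\phi,T]f$,
split both functions along the dyadic cubes of edge length $2^{-j}$. The pairs of cubes which do not touch are represented by the kernel.
On a pair which touches, subtract from $\phi$ one of its values there. The $L^2$ boundedness of $T$ then shows that all such pairs
together contribute $O(2^{-j})$. Letting $j\to\infty$ gives \eqref{e-ker} for these $f$. The general case follows by truncation.

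\emph{Step 3: the approximating operator.} Fix $\mu>0$ and $\beta\in(\frac1{1+\delta},1)$. For $i\in\nn$, put
$$\mathcal G_i:=\{Q:\ 2^{i-1}\mu<w_Q\le2^i\mu\}\quad\text{and}\quad m_i:=\lceil2^{i\beta}\rceil.$$
For $Q\in\mathcal G_i$, divide $E_Q$ into cubes of edge length $\ell(Q)/m_i$. For $x\in Q$, replace $K(x,\cdot)$ on each of these
cubes by its Taylor polynomial of degree one at the center. This defines a kernel $K_Q$ on $Q\times E_Q$ with
$$|K-K_Q|\ls m_i^{-1-\delta}|Q|^{-1}.$$
The operator with kernel $[\phi(x)-\phi(y)]K_Q(x,y)\mathbf 1_{Q\times E_Q}(x,y)$ has rank at most $2(n+1)6^nm_i^n$.
Let $F$ be the sum of these operators over the finitely many $Q$ with $w_Q>\mu$. By \eqref{e-count} and $\beta<1$,
$$\rank F\le C\sum_{i\ge1}2^{i\beta n}(2^i\mu)^{-n}\le C_0\mu^{-n}.$$
By \eqref{e-piece}, \eqref{e-carl}, and $\beta(1+\delta)>1$,
$$\int_{\rn}\big|g\,([\phi,T]-F)f\big|\ls\mu+\sum_{i\ge1}2^{-i\beta(1+\delta)}2^i\mu\ls\mu.$$
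Thus $\|[\phi,T]-F\|_{X\to X}\ls\mu$. The choice $\mu:=(2C_0/N)^{1/n}$ gives $\rank F<N$ and proves the proposition.
\end{proof}

\subsection{Two-Sided Estimates for Every Approximation Number}\label{s33}

The lower estimate rests on two lemmas. The first one detects the oscillation on a single cube.
It is a variant of the testing argument in \cite{H21}.

\begin{lemma}\label{l-test}
Let $T$ be non-degenerate. There are constants $c,C_1>0$ such that, for any $b\in\BMO$ and any cube $Q$,
one can find $f_Q^\circ$ and $g_Q^\circ$ with $|f_Q^\circ|\le\mathbf 1_Q$, $|g_Q^\circ|\le\mathbf 1_{C_1Q}$, and
$$\int_{\rn}g_Q^\circ\,[b,T]f_Q^\circ\ge c\,|Q|\osc_0(b;Q).$$
\end{lemma}

\begin{proof}
Let $y_0$ be the center of $Q$, and let $L$ be a large constant. Choose $x_0$ with $|x_0-y_0|\ge L\ell(Q)$ such that
$K_0:=K(x_0,y_0)$ satisfies $|K_0|\ge c_0L^{-n}|Q|^{-1}$. The size estimate for $K$ forces $|x_0-y_0|\le CL\ell(Q)$.
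Put $R:=Q+x_0-y_0$. For large $L$, the cubes $Q$ and $R$ are disjoint, and $|K-K_0|\le CL^{-\delta}|K_0|$ on $R\times Q$,
where $C$ is independent of $L$. Set
$$\Omega:=\fint_Q|b-b_Q|+\fint_R|b-b_R|+|b_R-b_Q|\ge\fint_R\fint_Q|b(x)-b(y)|\,dy\,dx$$
and
$$\Lambda(f,g):=\fint_R\fint_Q[b(x)-b(y)]f(y)g(x)\,dy\,dx.$$

We have $\Lambda(1,1)=b_R-b_Q$. If $|\zeta|=1$ and $\zeta(b-b_Q)=|b-b_Q|$ on $Q$, then
$\Lambda(\frac12(\zeta-\zeta_Q),1)=-\frac12\fint_Q|b-b_Q|$, and there is a similar identity for $R$.
Hence $|\Lambda(f,g)|\ge\Omega/6$ for some $f$ and $g$ with $|f|\le\mathbf 1_Q$ and $|g|\le\mathbf 1_R$. For these functions,
$$\bigg|\int_{\rn}g\,[b,T]f\bigg|\ge|K_0|\,|Q|^2\Big(\frac16-CL^{-\delta}\Big)\Omega.$$
It remains to fix $L$ with $CL^{-\delta}\le1/12$ and to multiply $g$ by a constant of modulus one.
\end{proof}

The second lemma combines these test functions over a packing by means of a trace, as is done on Hilbert spaces in \cite{RS}.

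\begin{lemma}\label{l-trace}
Let $X$ be admissible and $T$ non-degenerate. For any $b\in\BMO$ and $m\in\zz_+$,
$$2^mJ_{2^m}(b)\ls\sum_{i=0}^m2^ia_{2^i}([b,T];X).$$
\end{lemma}

\begin{proof}
Write $A:=[b,T]$ and $a_N:=a_N(A;X)$. Given a packing $\{Q_j\}$ of $2^m$ cubes, define
$$Bh:=\sum_j\frac1{|Q_j|}\bigg(\int_{\rn}h\,g_{Q_j}^\circ\bigg)f_{Q_j}^\circ.$$
The cubes are disjoint, so $|Bh|\le C_1^n\cm h$. Thus $\|B\|_{X\to X}\ls1$ and $\rank B\le2^m$. By Lemma \ref{l-test},
$$\tr(AB)=\sum_j\frac1{|Q_j|}\int_{\rn}g_{Q_j}^\circ\,Af_{Q_j}^\circ\ge c\,2^m\min_j\osc_0(b;Q_j).$$

Let $\varepsilon>0$. For $0\le i\le m$, choose $F_i$ with $\rank F_i<2^i$ and $\|A-F_i\|\le a_{2^i}+\varepsilon$. Then $F_0=0$ and
$$AB=\sum_{i=0}^{m-1}(F_{i+1}-F_i)B+(A-F_m)B.$$
The trace of an operator of finite rank is the sum of its eigenvalues, so its modulus is at most the rank times the norm.
Applying this to each term gives $|\tr(AB)|\ls\sum_{i=0}^m2^i(a_{2^i}+\varepsilon)$.
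Now let $\varepsilon\to0$ and take the supremum over the packings.
\end{proof}

We come to the main theorem of the article.

\begin{theorem}\label{t-main}
Let $n\ge2$, let $X$ be an admissible ball Banach function space on $\rn$, and let $T$ be a non-degenerate
Calder\'on--Zygmund operator with a $1$-order standard kernel. Then there is a constant $C$, depending only on $n$, $X$, and $T$,
such that, for any $b\in\BMO$ and $N\in\nn$,
$$C^{-1}J_N(b)\le a_N([b,T];X)\le CJ_N(b).$$
Consequently, all four quantities in \eqref{e-main} are equivalent. The upper estimate does not require non-degeneracy.
\end{theorem}

\begin{proof}
Write $a_N:=a_N([b,T];X)$ and $J_N:=J_N(b)$. Let $\lambda>J_N$, and take $\phi$ as in \eqref{e-near}.
By Lemma \ref{l-rdf} and Proposition \ref{p-up},
$$a_N\le\|[b-\phi,T]\|_{X\to X}+a_N([\phi,T];X)\ls\|b-\phi\|_\BMO+N^{-1/n}\|\nabla\phi\|_{L^n}\ls\lambda.$$
This is the upper estimate.

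Together with Corollary \ref{c-reg}, it gives $a_{2^i}\ls2^{(m-i)/n}J_{2^m}$ for $0\le i\le m$.
Let $1\le\nu\le m$. In Lemma \ref{l-trace}, use this bound for $i<m-\nu$, and use $a_{2^i}\le a_{2^{m-\nu}}$ for the other $i$.
We obtain
$$J_{2^m}\le C_2\,2^{-\nu(1-1/n)}J_{2^m}+C_2\,a_{2^{m-\nu}},$$
where $C_2$ is independent of $\nu$, $m$, and $b$. Since $n\ge2$, we can fix $\nu$ so that the first coefficient is at most $1/2$.
As $J_{2^m}$ is finite, it follows that $J_{2^m}\le2C_2a_{2^{m-\nu}}$ for all $m\ge\nu$.

Given $N$, choose $m$ with $N\le2^{m-\nu}<2N$. Using Corollary \ref{c-reg} once more, we conclude that
$$J_N\ls2^{(\nu+1)/n}J_{2^m}\ls a_{2^{m-\nu}}\le a_N.$$
The remaining equivalences in \eqref{e-main} are those of Theorem \ref{t-K}.
\end{proof}

\begin{corollary}\label{c-cons}
Under the hypotheses of Theorem \ref{t-main}, write $a_N(b):=a_N([b,T];X)$. The following hold for all $b\in\BMO$.
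\begin{itemize}
\item[\rm(i)] $a_N(b)\ls(M/N)^{1/n}a_M(b)$ whenever $N\le M$. In particular, $\|b\|_\BMO\ls M^{1/n}a_M(b)$ for every $M$.
\item[\rm(ii)] If $\Phi$ is a quasiconformal homeomorphism of $\rn$, then $a_N(b\circ\Phi)\sim a_N(b)$, uniformly in $N$ and $b$.
\item[\rm(iii)] $\lim_Na_N(b)\sim\inf_{\phi\in C_c^\infty(\rn)}\|b-\phi\|_\BMO$.
\item[\rm(iv)] $\liminf_NN^{1/n}a_N(b)\sim\sup_NN^{1/n}a_N(b)\sim\|\nabla b\|_{L^n}$, where the last norm is infinite if $b\notin\dot W^{1,n}$.
\item[\rm(v)] For $r\in(n,\infty)$ and $q\in(0,\infty]$, the sequence $\{a_N(b)\}_N$ belongs to $\ell^{r,q}$ if and only if
$b\in(\BMO,\dot W^{1,n})_{n/r,q}$.
\end{itemize}
\end{corollary}

\begin{proof}
Part (i) follows from Corollary \ref{c-reg}. Composition with $\Phi$ or with $\Phi^{-1}$ is bounded on $\dot W^{1,n}$ and,
by Reimann's theorem \cite{Re}, on $\BMO$. So it preserves $\ck$ up to constants, which is (ii).

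For (iii), note that $\lim_{t\to0}\ck(t,b)\le\|b-\phi\|_\BMO$ for every $\phi\in C_c^\infty(\rn)$. The reverse estimate is contained in \eqref{e-near}.

For (iv), the upper bound is $\ck(t,b)\le t\|\nabla b\|_{L^n}$. Conversely, let $L$ be a finite number larger than $\liminf_NN^{1/n}J_N(b)$.
Then \eqref{e-near} provides $\phi_j$ with $\|b-\phi_j\|_\BMO\to0$ and $\|\nabla\phi_j\|_{L^n}\ls L$.
Since $\nabla\phi_j\to\nabla b$ as distributions, $\|\nabla b\|_{L^n}\ls L$.

Finally, $\dot W^{1,n}\subset\BMO$ by \eqref{e-poin}, so $\ck(t,b)\sim\ck(1,b)$ for $t\ge1$. Thus (v) is the definition of the
real interpolation space, discretized at the points $t=N^{-1/n}$.
\end{proof}

The restriction in Corollary \ref{c-cons}(i) is the only one.

\begin{corollary}\label{c-inv}
Under the hypotheses of Theorem \ref{t-main}, let $\{\sigma_N\}_{N\in\nn}$ be a non-increasing sequence of positive numbers.
There is $b\in\BMO$ with $a_N([b,T];X)\sim\sigma_N$ for all $N$ if and only if
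$$\sup_{N\le M}\frac{N^{1/n}\sigma_N}{M^{1/n}\sigma_M}<\infty.$$
\end{corollary}

\begin{proof}
Only the sufficiency remains to be proved. We use the standard discretization of quasi-concave functions.
After replacing $\sigma_N$ by the equivalent non-increasing sequence $N^{-1/n}\max_{j\le N}j^{1/n}\sigma_j$, we may assume that
$\tau_N:=N^{1/n}\sigma_N$ does not decrease. In particular, $\sigma_{N+1}\ge\sigma_N/2$.
Let $N_0:=1$, and let $N_{i+1}$ be the least $N$ with $\sigma_N\le\sigma_{N_i}/2$ and $\tau_N\ge2\tau_{N_i}$, if there is one.

Fix a non-zero $\psi\in C_c^\infty((0,1)^n)$. Let $b$ be a sum of multiples of translates of $\psi$ by distinct points of $2\zz^n$.
For each $i$, take $N_i$ translates with coefficient $\sigma_{N_i}$. Take also infinitely many with coefficient $\sigma_\infty:=\lim_N\sigma_N$.
Testing $\ck$ with the part of $b$ which corresponds to the indices $N_i\le N$, we get
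$$J_N(b)\ls\sigma_N+N^{-1/n}\bigg(\sum_{N_i\le N}\tau_{N_i}^n\bigg)^{1/n}\ls\sigma_N.$$

By construction, $\sigma_{N_i}\ls J_{N_i}(b)$ for all $i$, and $\sigma_\infty\ls J_N(b)$ for all $N$. Given $N$, let $i$ be the last index with $N_i\le N$.
If $\tau_N<2\tau_{N_i}$, then Corollary \ref{c-reg} gives $\sigma_N\ls(N_i/N)^{1/n}J_{N_i}(b)\ls J_N(b)$.
Otherwise $\sigma_M>\sigma_{N_i}/2\ge\sigma_N/2$ for all $M\ge N$ which precede $N_{i+1}$.
If $N_{i+1}$ exists, this gives $\sigma_N\le4\sigma_{N_{i+1}}\ls J_{N_{i+1}}(b)\le J_N(b)$. If it does not, then $\sigma_N\le2\sigma_\infty\ls J_N(b)$.
Hence $J_N(b)\sim\sigma_N$, and Theorem \ref{t-main} applies.
\end{proof}

\begin{remark}
\begin{itemize}
\item[(i)] On $L^2(\rn)$, parts (iii)--(v) of Corollary \ref{c-cons} recover results of \cite{U,JW,RS,CST,LMSZ}, and on admissible spaces
part (iii) is a quantitative version of a compactness criterion of the kind proved in \cite{TYYZ}.
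They are listed to show that they all follow from the single estimate \eqref{e-main}.
\item[(ii)] By Remark \ref{r-num}(ii), $[b,T]\in S^{r,\infty}(L^2)$ exactly when $b$ belongs to the weak version of
$JN_{(r,1,0)_{1/r}}$. This characterizes a space defined by arbitrary packings through commutators.
\item[(iii)] Both estimates of Theorem \ref{t-main} fail for the Hilbert transform on the line. The symbol
$\mathbf 1_{(0,\infty)}$ has $J_2=0$, although its commutator is not compact. The symbol $(x+i)^{-1}$ has a commutator of rank one,
although all its John--Nirenberg numbers are positive. The first example also shows that Theorem \ref{t-K} and
Corollary \ref{c-reg} have no analogue for $\BMO(\mathbb R)$.
\item[(iv)] In this section, the differentiability of the kernel was used only in Step 3 of the proof of Proposition \ref{p-up}.
Theorem \ref{t-main} therefore remains true for a $0$-order standard kernel on any admissible space on which the conclusion of that
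proposition holds. We do not know whether this is the case on every admissible space.
\end{itemize}
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{AAK} V. M. Adamyan, D. Z. Arov and M. G. Krein, Analytic properties of Schmidt pairs for a Hankel
operator and the generalized Schur--Takagi problem, Math. USSR-Sb. 15 (1971), 31--73.

\bibitem{BDS} C. Bennett, R. A. DeVore and R. Sharpley, Weak-$L^\infty$ and BMO, Ann. of Math. (2) 113 (1981), 601--611.

\bibitem{BBM} J. Bourgain, H. Brezis and P. Mironescu, A new function space and applications, J. Eur. Math. Soc. 17 (2015), 2083--2101.

\bibitem{Br} Yu. Brudnyi, Nonlinear piecewise polynomial approximation and multivariate $BV$ spaces of a
Wiener--L.~Young type. I, arXiv:1511.03971.

\bibitem{CK} P. B. Callahan and S. R. Kosaraju, A decomposition of multidimensional point sets with applications to
$k$-nearest-neighbors and $n$-body potential fields, J. ACM 42 (1995), 67--90.

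\bibitem{CPP} D. Chung, M. C. Pereyra and C. P\'erez, Sharp bounds for general commutators on weighted Lebesgue spaces,
Trans. Amer. Math. Soc. 364 (2012), 1163--1177.

\bibitem{CDPX} A. Cohen, R. DeVore, P. Petrushev and H. Xu, Nonlinear approximation and the space $BV(\mathbb R^2)$,
Amer. J. Math. 121 (1999), 587--628.

\bibitem{CRW} R. R. Coifman, R. Rochberg and G. Weiss, Factorization theorems for Hardy spaces in several variables,
Ann. of Math. (2) 103 (1976), 611--635.

\bibitem{CST} A. Connes, D. Sullivan and N. Teleman, Quasiconformal mappings, operators on Hilbert space, and local
formulae for characteristic classes, Topology 33 (1994), 663--681.

\bibitem{DGT} G. Dafni, R. Gibara and T. Takala, A $BLO$-type John--Nirenberg space and maximal functions, arXiv:2612.08476.

\bibitem{DHKY} G. Dafni, T. Hyt\"onen, R. Korte and H. Yue, The space $JN_p$: nontriviality and duality,
J. Funct. Anal. 275 (2018), 577--603.

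\bibitem{DS} G. Dafni and S. Shaabani, A dyadic approach to weak characterizations of function spaces, arXiv:2409.07395.

\bibitem{Fe} C. Fefferman, The uncertainty principle, Bull. Amer. Math. Soc. (N.S.) 9 (1983), 129--206.

\bibitem{Fr} R. L. Frank, A characterization of $\dot W^{1,p}(\mathbb R^d)$, Pure Appl. Funct. Anal. 9 (2024), 53--68.

\bibitem{FSZ} R. L. Frank, F. Sukochev and D. Zanin, Asymptotics of singular values for quantum derivatives,
Trans. Amer. Math. Soc. 376 (2023), 2047--2088.

\bibitem{GLW} Z. Gong, J. Li and B. D. Wick, Besov spaces, Schatten classes and weighted versions of the quantised derivative,
Anal. Math. 49 (2023).

\bibitem{Go} T. F. Gonzalez, Clustering to minimize the maximum intercluster distance, Theoret. Comput. Sci. 38 (1985), 293--306.

\bibitem{H12} T. Hyt\"onen, The sharp weighted bound for general Calder\'on--Zygmund operators, Ann. of Math. (2) 175 (2012), 1473--1506.

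\bibitem{H21} T. Hyt\"onen, The $L^p$-to-$L^q$ boundedness of commutators with applications to the Jacobian operator,
J. Math. Pures Appl. (9) 156 (2021), 351--391.

\bibitem{H24} T. Hyt\"onen, Schatten properties of commutators on metric spaces, arXiv:2411.02613.

\bibitem{JW} S. Janson and T. H. Wolff, Schatten classes and commutators of singular integral operators, Ark. Mat. 20 (1982), 301--310.

\bibitem{JTYYZ} H. Jia, J. Tao, D. Yang, W. Yuan and Y. Zhang, Boundedness of Calder\'on--Zygmund operators on special
John--Nirenberg--Campanato and Hardy-type spaces via congruent cubes, arXiv:2108.01517.

\bibitem{JN} F. John and L. Nirenberg, On functions of bounded mean oscillation, Comm. Pure Appl. Math. 14 (1961), 415--426.

\bibitem{KK} S. Kislyakov and N. Kruglyak, Extremal Problems in Interpolation Theory, Whitney--Besicovitch Coverings,
and Singular Integrals, Birkh\"auser, Basel, 2013.

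\bibitem{KT} R. Korte and T. Takala, The John--Nirenberg space: equality of the vanishing subspaces $VJN_p$ and $CJN_p$, arXiv:2303.12064.

\bibitem{LO} A. K. Lerner and S. Ombrosi, A boundedness criterion for general maximal operators, Publ. Mat. 54 (2010), 53--71.

\bibitem{LMSZ} S. Lord, E. McDonald, F. Sukochev and D. Zanin, Quantum differentiability of essentially bounded functions on
Euclidean space, J. Funct. Anal. 273 (2017), 2353--2387.

\bibitem{LN} E. Lorist and Z. Nieraeth, Banach function spaces done right, Indag. Math. 35 (2024), 247--268.

\bibitem{Pe} V. V. Peller, Hankel Operators and Their Applications, Springer, New York, 2003.

\bibitem{Re} H. M. Reimann, Functions of bounded mean oscillation and quasiconformal mappings, Comment. Math. Helv. 49 (1974), 260--276.

\bibitem{RS} R. Rochberg and S. Semmes, Nearly weakly orthonormal sequences, singular value estimates, and
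Calder\'on--Zygmund operators, J. Funct. Anal. 86 (1989), 237--306.

\bibitem{SHYY} Y. Sawano, K.-P. Ho, D. Yang and S. Yang, Hardy spaces for ball quasi-Banach function spaces,
Dissertationes Math. 525 (2017), 1--102.

\bibitem{TYY} J. Tao, D. Yang and W. Yuan, John--Nirenberg--Campanato spaces, Nonlinear Anal. 189 (2019), 111584.

\bibitem{TYYZ} J. Tao, D. Yang, W. Yuan and Y. Zhang, Compactness characterizations of commutators on ball Banach function spaces,
Potential Anal. 58 (2023), 645--679.

\bibitem{U} A. Uchiyama, On the compactness of operators of Hankel type, T\^ohoku Math. J. (2) 30 (1978), 163--171.

\end{thebibliography}

\end{document}
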